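\documentclass[aps,prd,preprint,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\begin{document}

\title{Mass Spectrum of the $CP(N-1)$ Model for Large $N$\\ in the Schr\"odinger Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the low-lying energies of the 1+1 dimensional lattice $CP(N-1)$ model at large but finite $N$, for any coupling, with errors that are controlled uniformly in the volume. The lightest non-singlet state is proved to have mass $2m+\epsilon_1N^{-2/3}+o(N^{-2/3})$, where $m$ solves the Gaussian gap equation and $\epsilon_1$ is an explicit multiple of the first zero of ${\rm Ai}'$. We also derive the whole tower of mesons predicted by Witten, and the vacuum energy through order $1/N$. The $SU(N)$ symmetry is kept intact and no mass counter-term is needed.
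\end{abstract}
\maketitle

\section{Introduction}

In the Schr\"odinger representation \cite{Sym}, the masses and the vacuum energy of a field theory are eigenvalues of an operator on wave functionals, and Gaussian functionals provide the simplest approximation to them. Oh and Pachos \cite{OP} applied this approximation to the $CP(N)$ model. With a mass counter-term that breaks the global symmetry, they obtained a gap equation for a mass $m$ and the vacuum energy at leading order in $N$. Their method gives no estimate of the error, and it does not say how $m$ is related to the spectrum of the Hamiltonian.

The expected relation comes from the formal $1/N$ expansion \cite{DLD,Wit}. A gauge field is generated dynamically and confines the quanta of mass $m$ by a string of tension $6\pi m^2/N$. The physical particles should therefore be mesons, whose masses exceed $2m$ by amounts of order $N^{-2/3}$ \cite{Wit,HHR,CR}. The lattice version of this picture is worked out in \cite{RV}. Rigorous results are available for spherical targets. Kupiainen \cite{Kup} justified the $1/N$ expansion of the lattice $O(N)$ model and proved a mass gap for large $N$; see also \cite{Kop,DS}. Exponential decay has recently been proved for all $N\ge3$ at every coupling \cite{OAI1,DHY}, with sharp mass bounds for $O(4)$ \cite{OAI2}. Those models do not confine. We know of no earlier derivation of the $CP(N-1)$ meson masses with control of the errors.

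In this paper we give such a derivation. We first show that the Gaussian approximation becomes exact, up to a bulk factor, on a torus whose area is of order $N$. This is the smallest area on which the string tension is visible. We then pass to arbitrary volume with the box-doubling argument of \cite{OAI2}. The quanta are represented by random walks \cite{BFS} and estimated by reflections \cite{FILS}, a combination due to Kupiainen \cite{Kup}. The new point here is a choice of reflection cells for which the estimate retains the exact string tension. This makes the lower and upper bounds on the mass agree at order $N^{-2/3}$.

\section{Large $N$ $CP(N-1)$ model}

We use the standard regularization \cite{RV} on a periodic square lattice with $V=LT$ sites. Throughout, the periods $L$ and $T$ are powers of two. Each site carries a unit vector $z_x\in{\bf C}^N$ and each link a phase $U_{xy}=\bar U_{yx}$. The partition function is
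\be
Z(L,T)=\int\prod_x d\nu_0(z_x)\prod_{\langle xy\rangle}dU_{xy}\,
\exp\Big(2N\beta\sum_{\langle xy\rangle}\re z_x^\dagger U_{xy}z_y\Big),
\label{Z}
\ee
where $d\nu_0$ and $dU$ are the invariant probability measures and $\beta=1/g$ is fixed. The classical continuum limit is the action of \cite{OP}, whose $N$ is our $N-1$.

A wave functional is a function of the variables in one time slice, square integrable for the factors of (\ref{Z}) that belong to the slice. The Hamiltonian $H$ is defined by the transfer operator $e^{-H}$, which has the Bessel kernel $\prod_xI_0(2N\beta|z_x^\dagger z'_x|)$. Expansion in powers of $|z^\dagger z'|^2$ shows that this operator is positive semidefinite. We assign infinite energy to its null space. The eigenfunctions of finite energy depend only on the points of $CP(N-1)$ defined by the $z_x$, and $Z(L,T)=Z(T,L)=\Tr e^{-TH}$. Since the kernel is pointwise positive, there is a unique positive normalized vacuum $\Omega$, with energy $E_0$. Let $M$ be the lowest eigenvalue of $H-E_0$ on states orthogonal to the $SU(N)$ singlets.

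Write $\int_p=\int_{[-\pi,\pi]^2}d^2p/(2\pi)^2$ and
\be
D(p)=a-2\cos p_1-2\cos p_2,\qquad a=2+2\cosh m,\qquad \kappa=1/a<1/4 .
\ee
We define $m$ and $\sigma$ by
\be
\beta=\int_p\frac1{D(p)},\qquad\qquad
\frac1\sigma=\frac23\int_p\frac{\cos p_1\cos p_2}{D(p)^2}.
\label{gap}
\ee
The first relation is the Gaussian gap equation, and it has exactly one solution $m>0$ for each $\beta>0$. We shall see that $\sigma/N>0$ is the string tension. The relative motion of two quanta will be governed by
\be
h=-\frac1{\sinh m}\frac{d^2}{du^2}+\sigma|u|,\qquad h\psi_k=\epsilon_k\psi_k,\qquad
\epsilon_k=\Big(\frac{\sigma^2}{\sinh m}\Big)^{1/3}\zeta_k .
\ee
Here the $\psi_k$ are real and normalized, and $-\zeta_1>-\zeta_2>\dots$ are alternately the zeros of ${\rm Ai}'$ and ${\rm Ai}$, with $\zeta_1=1.0187\ldots$. As trial states we take two quanta joined by a straight string of length $|r|$:
\be
\Phi_r=\frac{2\beta N^{7/6}\sinh m}{\sqrt L}\sum_x\bar z^1_x\,U_{x,x\pm1}\cdots U_{x+r\mp1,x+r}\,z^2_{x+r}\;\Omega .
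\label{Phi}
\ee
They are gauge invariant, have zero momentum, and belong to the adjoint representation.

{\it Fix any $\beta>0$. Let $N\to\infty$, and let $L$ depend on $N$ in any way such that $L/N^{1/3}\to\infty$. We shall prove the following statements.}

{\bf (A)} {\it The vacuum energy satisfies $E_0/L=-f_N+o(1/N)$, where}
\be
f_N=Nf_0-\tfrac12\log N+f_1+\frac{f_2}N,\qquad f_0=\beta a-1-\int_p\log\big(\beta D(p)\big),
\label{fN}
\ee
{\it and $f_1,f_2$ are given in (\ref{f12}). If $L\ge N$ and $N$ is large, every excited state, singlet or not, lies at least $1/\log^2N$ above the vacuum.}

{\bf (B)} {\it The non-singlet mass gap is}
\be
M=2m+\epsilon_1N^{-2/3}+o(N^{-2/3}).
\label{mass}
\ee

{\bf (C)} {\it If the integers $t,r,r'$ satisfy $t/N^{2/3}\to\tau>0$, $r/N^{1/3}\to u$ and $r'/N^{1/3}\to u'$, then}
\be
\langle\Phi_r,e^{-t(H-E_0-2m)}\Phi_{r'}\rangle\longrightarrow\sum_k\psi_k(u)\psi_k(u')e^{-\tau\epsilon_k}.
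\label{kernel}
\ee
{\it For every $k$, the operator $H-E_0$ has an adjoint eigenvalue $2m+\epsilon_kN^{-2/3}+o(N^{-2/3})$ at zero momentum.}

There is no upper restriction on $L$, so the limit $L\to\infty$ may be taken first. Below, $C$ and $c$ are positive constants independent of $N$ and $L$, $|\cdot|$ is the Euclidean norm, $|\cdot|_1$ is the $\ell^1$ norm, and $\ell=\lceil\log^2N\rceil$. The number of steps of a walk $\omega$ is $|\omega|$.

To introduce the walks, put $\lambda=N\beta a$ and define
\be
d\nu_n(z)=\frac{\Gamma(N)}{\pi^N}\,d^{2N}z\;\lambda\int\frac{d\alpha}{2\pi}\,e^{\lambda(1+i\alpha)(1-|z|^2)}q^n,\qquad q=\frac1{1+i\alpha}.
\ee
For $n=0$ this is the measure on the sphere. For $n\ge1$ it is a {\it positive} measure on the unit ball, with density proportional to $(1-|z|^2)^{n-1}$. Consider labels $(n,j)$, consisting of integers $n_x\ge0$ on the sites and integer currents $j$ on the links. Let $Z(n,j)$ be (\ref{Z}) with $\nu_0$ replaced by $\nu_{n_x}$ at each site and with $U^j=\prod U_{xy}^{j_{xy}}$ inserted. Then $|Z(n,j)|\le Z(n,0)$. Integration over $z$ gives
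\be
Z(n,j)=\Big(\frac{\Gamma(N)\lambda^{1-N}e^\lambda}{2\pi}\Big)^V\!\int dU\,d\alpha\;U^j\prod_xe^{i\lambda\alpha_x}q_x^{N+n_x}\,\det(1-\kappa qU)^{-N},
\label{dual}
\ee
where $U$ in the determinant is the hopping matrix.

At fixed $\alpha$ and $U$, the propagator is $\lambda^{-1}(1-\kappa qU)^{-1}q$. Its geometric series converges because $|q|\le1$ and $4\kappa<1$. By Wick's theorem, the expectation of a monomial in $z,\bar z,U$ is therefore
\be
\sum_{\rm pairings}\ \sum_{\{\omega\}}\ W(n,j)\prod_\omega\lambda^{-1}\kappa^{|\omega|},\qquad W(n,j)=\frac{Z(n,j)}{Z}.
\label{walks}
\ee
There is one walk $\omega$ for each contracted pair. The label $n_x$ counts the visits of the walks to $x$, and $j$ is the current of the walks plus that of the links in the monomial.

\section{Gaussian Approximation}

Let $F_p\in(-\pi,\pi]$ be the flux through the plaquette $p$. If $j=\partial w$ is the boundary of an integer function $w$ on plaquettes, then $U^j=e^{iw\cdot F}$. In this section both sides of the torus are at least $\ell$, and
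\be
s=\sigma V/N
\ee
stays between two positive constants. We show that
\be
|Z(n,j)|\le Ce^{Vf_N}\quad\text{for all labels},
\label{bound}
\ee
and that, uniformly over labels with $|w|^2\le CN$ and $|n|^2+|\partial w|^2\le N^{9/10}$,
\be
Z(n,\partial w)=e^{Vf_N}\Big[\sum_{k\in{\bf Z}}e^{-\sigma|w+k|^2/N}+o(1)\Big].
\label{torus}
\ee

{\it Effective action.} Expand $-\log\det(1-\kappa qU)$ in rooted closed walks $\gamma$, with weights $c_\gamma=\kappa^{|\gamma|}/|\gamma|$. The non-contractible walks multiply the integrand of (\ref{dual}) by $\exp O(NV(4\kappa)^\ell)=1+o(1)$, uniformly in the fields. We may omit them, because we shall bound the integral of the absolute value by $Ce^{Vf_N}$. Each remaining walk lifts to the plane, where it has a winding function $w(\gamma)$ with $|w(\gamma)|_1\le|\gamma|^2$. Its field dependence is
\be
I_\gamma=e^{iw(\gamma)\cdot F}\prod_xq_x^{n_x(\gamma)},\qquad |I_\gamma|\le1,
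\ee
with the fields extended periodically and $\sum_xn_x(\gamma)=|\gamma|$.

Set $\alpha=\tan\theta$ with $|\theta|<\pi/2$, so that $q=e^{-i\theta}\cos\theta$, and write $\phi=(\theta,F)$. Then (\ref{dual}) becomes
\be
(NA_N)^V\int d\phi\;e^{-NS(\phi)}e^{iw\cdot F}\prod_x\frac{q_x^{n_x}}{\cos^2\theta_x},
\label{int}
\ee
where
\begin{align}
S&=\sum_x\big(i\theta_x-i\beta a\tan\theta_x-\log\cos\theta_x\big)+\sum_\gamma c_\gamma(1-I_\gamma),\\
d\phi&=\prod_x d\theta_x\prod_p\frac{dF_p}{2\pi}\;\sum_{Q\in{\bf Z}}2\pi\,\delta\Big(\sum_pF_p-2\pi Q\Big).
\label{dphi}
\end{align}
Since $\sum_\gamma c_\gamma=-V\int_p\log(\kappa D)$, Stirling's formula gives
\be
\log A_N=Nf_0-\tfrac12\log(2\pi N)+\log(\beta a)+\frac1{12N}+O(N^{-3}).
\label{AN}
\ee

Reversal of the walks shows that $S$ is even in $F$, and clearly $S(-\phi)=\overline{S(\phi)}$. The gap equation says that $1+\sum_\gamma c_\gamma n_x(\gamma)=\beta a$, so $S$ has no linear term. Its quadratic term is $\frac12\phi\cdot\Pi\phi$, with $\Pi=\Pi^\theta\oplus\Pi^F$ and
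\be
\Pi^\theta=\beta a+\sum_\gamma c_\gamma\,n(\gamma)\otimes n(\gamma),\qquad
\Pi^F=\sum_\gamma c_\gamma\,w(\gamma)\otimes w(\gamma)\ge2\kappa^4 .
\ee
The inequality comes from the walks around a single plaquette. The Fourier transforms $\hat\Pi^\theta(p)$ and $\hat\Pi^F(p)$ do not depend on the torus, and they are analytic, even and strictly positive. Hence $\Pi^{\pm1/2}$ have exponentially decaying kernels.

{\it String tension.} The number $\hat\Pi^F(0)$ is the sum of $c_\gamma{\cal A}(\gamma)^2$ over walks rooted at the origin, where ${\cal A}$ is the signed area. For a closed walk with steps $d_1,\dots,d_k$ one has $2{\cal A}=\sum_{i<l}d_i\times d_l$. Average its square over all closed walks of length $k$, whose steps can be permuted freely. Terms with four distinct indices vanish by antisymmetry. Put $X=\langle(d_1\times d_2)^2\rangle$ and $X'=\langle(d_1\times d_2)(d_1\times d_3)\rangle$. From $\sum d_i=0$ we get $X+(k-2)X'=0$, and so
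\be
4\langle{\cal A}^2\rangle=\binom k2X+2\binom k3X'=\frac{k(k-1)}6X .
\ee
The sum of $(d_1\times d_2)^2$ over these walks is $8\int_p\cos p_1\cos p_2\,(a-D)^{k-2}$. Summing over $k$, we recover the Landau--Peierls expression
\be
\hat\Pi^F(0)=\frac13\int_p\frac{\cos p_1\cos p_2}{D(p)^2}=\frac1{2\sigma}.
\label{LP}
\ee
In particular $\sigma>0$.

{\it Large fields.} Since $\cos\theta\le e^{-\theta^2/2}$, the modulus of the integrand in (\ref{int}) is at most $e^{-(N-2)S_0}$, where
\be
S_0=\tfrac12|\theta|^2+\sum_\gamma c_\gamma(1-\re I_\gamma).
\ee
This function is smooth and even on all of ${\bf R}^{2V}$, and its Hessian at zero is again $\Pi$. For the walk around a plaquette, the inequalities $|q-1|\le|\theta|$ and $|1-I|^2\le2(1-\re I)$ give $|1-e^{iF_p}|^2\le4(1-\re I_\gamma)+8\sum_{x\in p}\theta_x^2$. Thus, in the variables $y=\Pi^{1/2}\phi$,
\be
S_0\ge c|y|^2\qquad\text{whenever }\max_p|F_p|\le4 .
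\label{stab}
\ee

We need a sharper form of this bound. Write $S_0=\frac12|y|^2+\VV(y)$. The third and fourth derivatives of $\VV$ are bounded, uniformly in $y$, by symmetric kernels whose sums over all indices but one are at most $C$. Indeed, derivatives of $I_\gamma$ produce only powers of $|\gamma|$. Since $\VV$ vanishes to third order at zero, $|\VV(y)|\le C\sum y_i^4$.

Split $y=y'+y''$, where $y''$ contains the components with $|y_i|>b$. Then
\be
\VV(y)-\VV(y')-\VV(y'')=\int_0^1\!\!\int_0^1dt_1dt_2\;y'\cdot\nabla^2\VV(t_1y'+t_2y'')\,y''.
\ee
As $\nabla^2\VV(0)=0$, the right side is bounded in modulus by $Cb^2|y''|_1+Cb|y''|^2\le2Cb|y''|^2$. For $y$ in the integration domain, the fluxes of $\Pi^{-1/2}y''$ are at most $\pi+Cb$. If $b$ is a small constant, (\ref{stab}) therefore applies to $y''$, and
\[
S_0(y)\ge\tfrac12|y'|^2-C\sum_i(y'_i)^4+\tfrac c2|y''|^2 .
\]
In terms of $\eta=\sqrt N\,y$, this implies
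\be
NS_0\ge\tfrac12|\eta|^2-\sum_i\Upsilon(\eta_i),\qquad \Upsilon(u)=\min(Cu^4/N,\;c_0u^2),\qquad c_0<\tfrac12 .
\label{sharp}
\ee

Let $\EE$ be the normalized average with weight $e^{-|\eta|^2/2}d\phi$, with $\theta$ and $F$ now running over the real line. Let $\GG$ equal $e^{-NS+|\eta|^2/2}\prod\cos^{-2}\theta_x$ on the original domain and zero outside it. We claim that $\GG$ is uniformly integrable.

Let $\hat e$ be the unit vector that is constant on the $F$ components and zero on the others. By (\ref{dphi}) and (\ref{LP}), the variable $\chi=\hat e\cdot\eta=2\pi Q/\sqrt{2s}$ is a discrete Gaussian with spacing of order one. The component of $\eta$ orthogonal to $\hat e$ is an independent standard Gaussian. If $\chi'$ is one more independent standard normal variable, then
\be
\xi=\eta+(\chi'-\chi)\hat e
\ee
is a standard Gaussian vector in ${\bf R}^{2V}$, independent of $\chi$.

By (\ref{stab}), the region $|\eta|^2>C_1V$ contributes at most $e^{-V}$ to $\EE|\GG|$ if $C_1$ is large. In the remaining region (\ref{sharp}) gives $|\GG|\le C\exp\sum\Upsilon(\eta_i)$. When averaging a positive function of $\eta$, we may impose $|\chi'|\le1$ at the cost of a factor two. Then $|\eta_i-\xi_i|\le C$ in this region. For every $\varepsilon>0$,
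\[
\Upsilon(u+v)\le(1+\varepsilon)^4\Upsilon(u)+(1+1/\varepsilon)^4\Upsilon(v).
\]
Choose $\varepsilon$ so that $(1+\varepsilon)^5c_0<1/2$. It follows that
\be
\EE\big[|\GG|^{1+\varepsilon};\,|\eta|^2\le C_1V\big]\le C\prod_i\EE\,e^{(1+\varepsilon)^5\Upsilon(\xi_i)}\le C(1+C/N)^{2V}\le C .
\ee
This proves the claim. Errors that tend to zero in probability can now be discarded.

{\it Small fields.} With probability tending to one, $\max|\eta_i|\le\log N$. On this event,
\be
\log\GG=iN^{-1/2}P_3(\eta)+N^{-1}P_4(\eta)+O(VN^{-3/2}\log^5N).
\ee
Here $P_3$ is a cubic form, and $P_4$ consists of the quartic terms and the term $N|\theta|^2$ from the Jacobian. By the symmetries of $S$, both are real and even in the $F$ components. Their kernels are periodizations of fixed, translation invariant, exponentially decaying kernels.

We may replace $\eta$ by $\xi$ in these polynomials. For $P_4/N$ the change is $O(V^{1/2}N^{-1}\log^3N)$ in probability. For $P_3$, the first two derivatives along $\hat e$ have zero mean and bounded variance, and the third vanishes. Wick's theorem gives ${\rm Var}\,P_4(\xi)=O(V)$, so $P_4/N$ may be replaced by its mean. The factor $\prod q_x^{n_x}$ tends to one, since $\EE(n\cdot\theta)^2\le C|n|^2/N$ and $|n|_1\le N^{9/10}$.

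Finally, $w\cdot F$ is the sum of a multiple of $\chi$ and a term $v\cdot\xi$. The vector $v$ has only $F$ components, $v\perp\hat e$, and $|v|\le C$. It remains to average $e^{iY}$, where
\[
Y=v\cdot\xi+N^{-1/2}P_3(\xi).
\]
The two terms are uncorrelated, by parity in $F$. Following \cite{NP}, decompose $Y=Y_1+Y_3$ into Hermite polynomials of degrees one and three. Integration by parts gives $\EE\,Ye^{itY}=it\,\EE\,\Sigma e^{itY}$, where $\Sigma=\nabla Y\cdot\nabla(Y_1+Y_3/3)$ has mean ${\rm Var}\,Y$. Apart from the constant $|v|^2$, $\Sigma$ is a sum of quasi-local polynomials with coefficients $v_i/\sqrt N$ and $1/N$. Hence ${\rm Var}\,\Sigma\le C(|v|^2/N+V/N^2)\to0$. Solving the differential equation in $t$ yields $\EE e^{iY}=e^{-{\rm Var}Y/2}+o(1)$, and therefore
\be
\EE\Big[\GG\,e^{iw\cdot F}\prod q_x^{n_x}\Big]=\exp\Big(\frac{\EE P_4(\xi)-\frac12\EE P_3(\xi)^2}N\Big)\,\EE\,e^{iw\cdot F}+o(1).
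\ee

Poisson summation over $Q$ evaluates the last Gaussian integral:
\be
\int d\phi\,e^{-|\eta|^2/2+iw\cdot F}=\frac{N^{-V}}{\sqrt{\det\Pi}}\sum_{k\in{\bf Z}}\exp\Big(-\frac{(w+k)\cdot(\Pi^F)^{-1}(w+k)}{2N}\Big).
\ee
Since $1/\hat\Pi^F(p)=2\sigma+O(p^2)$, the exponent is $-\sigma|w+k|^2/N+O(|\partial w|^2/N)$. By analyticity, $\log\det\Pi$ differs from $V\int_p\log(\hat\Pi^\theta\hat\Pi^F)$ by $O(Ve^{-c\ell})$. Together with (\ref{AN}), this proves (\ref{torus}) with
\be
f_1=\log(\beta a)-\frac12\int_p\log\big(2\pi\hat\Pi^\theta\hat\Pi^F\big),\qquad
f_2=\frac1{12}+\lim\frac{\EE P_4(\xi)-\frac12\EE P_3(\xi)^2}V .
\label{f12}
\ee
The limit is taken as both sides of the torus grow, and it exists because the kernels decay exponentially. The bound $\EE|\GG|\le C$ gives (\ref{bound}) for $j=0$, and hence for all $j$.

\section{Vacuum Energy}

We now enlarge the torus. The argument leading to (\ref{double}) is that of \cite{OAI2}, written for rectangles. With $H$ acting on a circle of length $L$, define
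\begin{align}
\delta(L,T)&=\Tr e^{-T(H-E_0)}-1,\nonumber\\
J(L,T)&=2\log Z(L,T)-\log Z(L,2T),\\
\Delta(L,T)&=4\log Z(L,T)-\log Z(2L,2T).\nonumber
\end{align}
The function $\delta$ decreases with $T$, and $\delta(L,2T)\le\delta(L,T)^2$. Consequently $0\le\log(1+\delta)\le J\le2\delta$. The symmetry of $Z$ gives
\be
\Delta(L,T)=2J(L,T)+J(2T,L)=2J(T,L)+J(2L,T).
\label{ident}
\ee

Suppose that $\Delta=\Delta(L,T)\le10^{-3}$. By (\ref{ident}), $\delta(L,T)$ and $\delta(2L,T)$ are at most $2\Delta$, so $J(2L,2T)\le8\Delta^2$. Applying (\ref{ident}) to $(L,2T)$, we find
\[
J(4T,L)\le2J(2T,L)+J(2L,2T)\le2\Delta+8\Delta^2 .
\]
Thus $\delta(4T,L)\le3\Delta$ and $J(4T,2L)\le18\Delta^2$. One more use of (\ref{ident}) completes the list
\be
\delta(L,T),\ \delta(2L,T),\ \delta(4T,L)\le3\Delta,\qquad \Delta(2L,2T)\le34\Delta^2 .
\label{double}
\ee
The numbers $\Delta_k=\Delta(2^kL,2^kT)$ therefore obey $34\Delta_k\le(34\Delta)^{2^k}$ and $\sum_k\Delta_k\le2\Delta$.

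Call a torus of Sec.~III a {\it reference torus} if $s\ge10$. For such a torus and large $N$, Eq.~(\ref{torus}) gives
\be
\Delta\le4\log\sum_ke^{-sk^2}+o(1)\le9e^{-s}<10^{-3}.
\ee
Since $J\ge0$, the quantity $V^{-1}\log Z$ does not increase when either side is doubled. Let $f$ be its limit as both sides grow. On a reference torus, $0\le\log Z-Vf=\sum_k4^{-k-1}\Delta_k\le\Delta$. Comparison with (\ref{torus}) yields
\be
|Vf-Vf_N|\le1,\qquad|\log Z-Vf_N|\le1 .
\label{free}
\ee

For a large fixed $K$, let $R_K$ and $T_K$ be the smallest powers of two with
\be
R_K\ge KN^{1/3},\qquad T_K\ge KN^{2/3}.
\ee
They define a reference torus, and $L\ge2R_K$ for large $N$. By monotonicity, $-E_0/L$ lies between $f$ and $(R_KT_K)^{-1}\log Z(R_K,T_K)$. Hence $|E_0/L+f_N|\le1/(K^2N)$. As $K$ is arbitrary, the first part of (A) follows.

For the second part, take a reference torus $R\times T$ with $\ell\le T<2\ell$. Then $R\le N$, and any $L\ge N$ has the form $2^kR$. By (\ref{double}), $\delta(L,2^kT)\le e^{-3\cdot2^k}$. Every excitation energy is thus at least $3/T\ge1/\log^2N$.

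\section{Confining Potential}

A {\it row} consists of two adjacent time slices and the time-like links between them. A labelled row defines an operator $\RR$ between the Hilbert spaces of its slices, which are built from the positive measures $\nu_{n_x}$. Its kernel is $\prod_x\int dU\,U^{j_x}\exp(2N\beta\,\re z_x^\dagger Uz_x')$. The quantity $Z(n,j)$ is the trace of a product of row operators. Currents on space-like links enter as unitary factors between them and do not affect norms.

We use the Schatten norms $\|B\|_k=[\Tr(BB^\dagger)^{k/2}]^{1/k}$. They decrease with $k$ and satisfy H\"older's inequality $|\Tr B_1\cdots B_k|\le\prod_i\|B_i\|_k$.

{\it Reflection bound.} Choose a reference torus $R_0\times T_0$ of area $V_0$, with $R_0\le L$, and a power of two $b\le R_0/2$. Divide the row into closed cells of width $b$, starting at any site. A cell is {\it occupied} if it carries a nonzero label. For such a cell, delete the currents on its two boundary links and tile the reference torus by repeated reflection of the cell. Reflection in time preserves the time-like currents, and reflection in space reverses them. Let $Z_{\rm cell}$ be the resulting labelled partition function. We claim that, for $T\ge T_0$,
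\be
\|\RR\|_T\le Z(L,T)^{1/T}\prod_{\rm occupied\ cells}\big(e^{-fV_0}Z_{\rm cell}\big)^{b/V_0}.
\label{chess}
\ee

This is a chessboard estimate \cite{FILS}, and its proof is short. The number $\|\RR\|_T^T$ is the partition function of the $L\times T$ torus labelled by the reflections of the row in time. Read in the space direction, it is the trace of a product of $L/b$ operators $B_i$, one for each cell. The currents on the cell boundaries are now unitary factors. The trace is thus at most $\prod_i\|B_i\|_{L/b}$. An empty cell contributes $Z(L,T)^{b/L}$, which is at least $e^{fbT}$. An occupied cell contributes at most $\|B_i\|_{R_0/b}$. This is the power $b/R_0$ of the partition function of an $R_0\times T$ torus tiled by the cell. That partition function has the form $\|\RR'\|_T^T$, for a row $\RR'$ of length $R_0$, and $\|\RR'\|_T^T\le\|\RR'\|_{T_0}^T=Z_{\rm cell}^{T/T_0}$. Multiplying the contributions gives (\ref{chess}). As $T\to\infty$, the left side tends to $\|\RR\|$ and $Z(L,T)^{1/T}$ tends to $e^{-E_0}$.

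First take $b=1$ and a reference torus with $\ell\le R_0<2\ell$ and $s<20$. From (\ref{bound}) and (\ref{free}) we obtain, for arbitrary labels and all $L\ge2\ell$,
\be
e^{E_0}\|\RR\|\le e^{C|n|_1/N},\qquad |W(n,j)|\le e^{C|n|_1/N}.
\label{crude}
\ee
In the first bound, $n$ is restricted to the two slices of the row. The second follows from (\ref{chess}) by H\"older's inequality and is uniform in $T\ge T_0$. For large $N$ we have $4\kappa e^{C/N}<1$, so the limit $T\to\infty$ may be taken term by term in (\ref{walks}). From now on, $W$ without a subscript denotes this limit.

{\it A row crossed by a string.} Suppose that the labels of a row are the sum of two clusters, with net currents $+1$ and $-1$. Suppose also that the clusters lie within distance $\ell^3$ of two sites $x$ and $y$ respectively, and that each has $|n|_1+|j|_1\le\ell^3$. Let $d$ be the distance between $x$ and $y$ on the circle. Then, for large $N$,
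\be
e^{E_0}\|\RR\|\le\exp\Big(\frac3{T_K}-\frac\sigma N\min\Big(d,\frac{R_K}3\Big)\Big).
\label{string}
\ee

To see this, apply (\ref{chess}) with $b=R_K$ and the reference torus $2R_K\times2T_K$, so that $b/V_0=1/(4T_K)$. If $d\le2R_K/3$, center a cell midway between $x$ and $y$. It is the only occupied cell, and we put $\varrho=d/R_K$. If $d>2R_K/3$, center a cell at $x$. It contains only the first cluster, and we put $\varrho=1/2$.

In both cases the reflected current is $\partial w$, with $w$ independent of time. Up to an overall sign, $w$ equals $1$ on a fraction $\varrho$ of the torus and $0$ elsewhere, except on $O(\ell^3T_K)$ plaquettes where $|w|\le2\ell^3$. Moreover $|n|^2+|\partial w|^2=O(\ell^6T_K)$. Hence (\ref{torus}) applies and gives
\be
e^{-V_0f_N}Z_{\rm cell}=\sum_ke^{-s[\varrho(k+1)^2+(1-\varrho)k^2]}+o(1)\le6\,e^{-s\min(\varrho,1-\varrho)} .
\ee
In the second case at most two further cells are occupied. For them we drop the currents and use (\ref{torus}) with $w=0$, which gives $e^{-V_0f_N}Z_{\rm cell}\le6$. Now $s/(4T_K)=\sigma R_K/N$ and $R_K\min(\varrho,1-\varrho)\ge\min(d,R_K/3)$. By (\ref{free}), the remaining factors amount to at most $(6e)^{3/(4T_K)}\le e^{3/T_K}$. This proves (\ref{string}).

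{\it Area law.} Let $(n,w)$ satisfy the conditions of (\ref{torus}), and be supported in a rectangle of width $O(N^{1/3})$ and height $O(N^{2/3})$. Then, uniformly in such labels,
\be
W(n,\partial w)=e^{-\sigma|w|^2/N}+o(1).
\label{area}
\ee

Indeed, for large $K$ the labels fit in the interior of an $R_K\times T_K$ rectangle. Let $W_{L,T}$ denote $W$ on an $L\times T$ torus. On the torus $2R_K\times2T_K$, the function $w$ vanishes on at least three quarters of the plaquettes. So (\ref{torus}) gives (\ref{area}) for $W_{2R_K,2T_K}$, with an additional error $O(e^{-\sigma K^2})$.

On a larger torus, let $B$ be the operator of a slab of height $T_K$ containing the labels, multiplied by $e^{T_KE_0}$. By (\ref{crude}), $\|B\|\le2$. Separating the vacuum term in the two traces, we get
\be
W_{L,T}=\frac{\Tr Be^{-(T-T_K)(H-E_0)}}{\Tr e^{-T(H-E_0)}}=\langle\Omega,B\Omega\rangle+O\big(\delta(L,T-T_K)\big).
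\ee
The same holds with space and time exchanged. Write $\Delta_k=\Delta(2^kR_K,2^kT_K)$ and let $k\ge1$. By (\ref{double}), any increase in the height of the torus $2^kR_K\times2^kT_K$ changes $W_{L,T}$ by
\[
O\big(\delta(2^kR_K,2^{k-1}T_K)\big)=O(\Delta_{k-1}).
\]
Doubling the width of the torus $2^kR_K\times2^{k+1}T_K$ changes it by
\[
O\big(\delta(2^{k+1}T_K,2^{k-1}R_K)\big)=O(\Delta_{k-1}).
\]
We double the height and the width alternately until the width is $L$, and then send the height to infinity. The total change is $O(\sum_k\Delta_k)=O(e^{-\sigma K^2})$, with a constant independent of $K$. Letting $N\to\infty$ and then $K\to\infty$ proves (\ref{area}).

\section{Mass Spectrum}

Lift a walk from slice $0$ to slice $t$ to the plane, and cut it at its first arrivals at the slices $1,\dots,t$. This gives $t$ first-passage {\it pieces}, followed by a last piece that begins and ends on slice $t$. Let $G(p)$ be the sum of $\kappa^{|\omega|}e^{ipx}$ over first-passage pieces, where $x$ is the spatial displacement. Separating the first step gives $G=\kappa(1+2G\cos p+G^2)$. Since $|G|<1$, the solution is
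\be
G(p)=e^{-E(p)},\qquad\cosh E(p)=\cosh m+1-\cos p .
\ee
The total weight of a first-passage piece is thus $e^{-m}$. That of the last piece is $(1-2\kappa-2\kappa e^{-m})^{-1}=a/(2\sinh m)$.

After division by these weights, the pieces are independent random objects. In this section $\PP$ and $\EE$ refer to their law. Their lengths have exponential tails, because $4\kappa<1$. The displacement of a first-passage piece has mean zero and variance $E''(0)=1/\sinh m$. We call a piece {\it long} if it has more than $\ell$ steps.

For two walks, let $r_i$ be the difference of their positions at the end of the $i$th piece. By Donsker's theorem, $N^{-1/3}(r_i-r_0)$, as a function of $i/N^{2/3}$, converges to a Brownian motion ${\cal B}$ with generator $(\sinh m)^{-1}d^2/du^2$.

{\it Lower bound.} The center of $SU(N)$ acts trivially on gauge invariant states. Every nontrivial irreducible representation with this property has the roots among its weights. It therefore suffices to consider states with the same diagonal charges as $\bar z^1z^2$. The vectors $O\Omega$, where $O$ is a gauge invariant monomial with these charges, span a dense subspace of this sector. We estimate
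\[
C_O(t)=\langle O\Omega,e^{-t(H-E_0)}O\Omega\rangle
\]
by means of (\ref{walks}). Each pairing contains a walk of flavor $1$ and a walk of flavor $2$ that join the slices $0$ and $t$, with opposite orientations. Select two such walks and cut them into pieces. Call the other walks {\it spectators}.

For $1\le i\le t$, call the row between slices $i-1$ and $i$ {\it good} if two conditions hold. First, no spectator and no long piece visits either slice. Second, neither selected walk has a long piece with index in $[i-1,i+\ell+1]$. Only pieces with indices in this interval can visit a good row. Its labels therefore satisfy the hypotheses of (\ref{string}), with $d={\rm dist}(r_i,L{\bf Z})$.

Let ${\cal L}$ be the sum of $|\omega|+1$ over the long pieces and the spectators. At most $3{\cal L}$ of the $t$ rows fail to be good. We use (\ref{string}) for the good rows and (\ref{crude}) for all other rows. With $v(r)=\min({\rm dist}(r,L{\bf Z}),R_K/3)$, the result is
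\be
|W(n,j)|\le\exp\Big(\frac{3t}{T_K}-\frac\sigma N\sum_{i=1}^tv(r_i)+\frac{C|n|_1}N+\frac{\sigma R_K}N{\cal L}\Big).
\ee

The last two terms factorize over pieces and spectators, and their coefficients tend to zero. The sums over the spectators and over the two last pieces, taken with free endpoints, are thus bounded independently of $t$. The $i$th pair of first-passage pieces acquires a factor $\rho_i\ge1$, with $\EE\rho_i\le1+C/N+Ce^{-c\ell}$. Consequently
\be
C_O(t)\le{\rm const}(O,N)\;e^{-2mt+3t/T_K}\;\sup_{r_0}\EE\prod_{i=1}^t\rho_i\,e^{-\sigma v(r_i)/N}.
\label{CO}
\ee
How large $N$ must be for this bound does not depend on $O$ or $t$.

Fix $\tau$ and divide the product into blocks of $\lfloor\tau N^{2/3}\rfloor$ steps. In one block, the factors $\rho_i$ change the average by $O(N^{-1/3})$. Take the starting point in $[-L/2,L/2]$. Since $L/N^{1/3}\to\infty$, we have $v(r_i)=\min(|r_i|,R_K/3)$ throughout the block with probability tending to one. The average over a block is therefore at most $\Xi(K,\tau)+o(1)$, where
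\be
\Xi(K,\tau)=\sup_u\EE\exp\Big(-\sigma\int_0^\tau\min\big(|u+{\cal B}_{\tau'}|,K/3\big)\,d\tau'\Big).
\ee
This is uniform in the starting point, because the functionals of the path are uniformly bounded and uniformly Lipschitz. By the Markov property, the bounds for the blocks multiply. The resulting decay rate in (\ref{CO}) is the same for all $O$, and the spectral theorem gives
\be
\liminf_{N\to\infty}N^{2/3}(M-2m)\ge-\frac3K-\frac1\tau\log\Xi(K,\tau).
\ee

Now let $K\to\infty$. Outside an event of vanishing probability, $\max|{\cal B}|\le K/24$. The truncation is then inactive for $|u|\le K/4$, while for $|u|>K/4$ the functional is at most $e^{-\sigma\tau K/5}$. By the Feynman--Kac formula, $\Xi(K,\tau)\to\|e^{-\tau h}1\|_\infty$. This limit is at most $Ce^{-\tau\epsilon_1}$, because $e^{-h}1\in L^2$ and $e^{-h}$ maps $L^2$ boundedly into $L^\infty$. Letting $\tau\to\infty$, we arrive at
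\be
M\ge2m+(\epsilon_1-o(1))N^{-2/3}.
\label{lower}
\ee

{\it Meson states.} For the states (\ref{Phi}) there is one pairing and there are no spectators. With the weights of the pieces found above, (\ref{walks}) becomes the identity
\be
\langle\Phi_r,e^{-t(H-E_0-2m)}\Phi_{r'}\rangle=N^{1/3}\,\EE\big[W(n,j);\ r_{t+1}\equiv r\ ({\rm mod}\ L)\big],\qquad r_0=r' .
\label{exact}
\ee
Let $t,r,r'$ scale as in (C). By (\ref{crude}), configurations with a long piece contribute $O(N^{1/3}te^{-c\ell})\to0$. On all other configurations $|W|\le2$.

We use two classical facts about an aperiodic walk on ${\bf Z}$ with centered increments of finite variance. The local limit theorem states that $\sqrt t\,\PP(r_t-r_0=x)$ approaches the Gaussian density at $x/\sqrt t$, uniformly in $x$. Liggett's theorem \cite{Lig} states that the rescaled walk, conditioned on an endpoint $x$ for which $x/\sqrt t$ converges, tends to the corresponding Brownian bridge. The extra increment $r_{t+1}-r_t$ has a fixed law and affects neither limit.

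Split the pieces into an earlier and a later half. A large displacement must occur in one half, where Kolmogorov's inequality bounds its probability. The other half produces the required endpoint with probability at most $C/\sqrt t$. This has two consequences. First,
\[
\sum_{k\ne0}\PP(r_{t+1}=r+kL)\le C\sqrt t/L^2=o(N^{-1/3}),
\]
so we may take $r_{t+1}=r$ in (\ref{exact}). Second, configurations in which either walk strays more than $AN^{1/3}$ in space from its starting point contribute $O(A^{-2})$.

In the configurations that remain, the two walks and the two strings form a closed curve in a rectangle of size $O(N^{1/3})\times O(N^{2/3})$. Let $w$ be its winding function. Replace each piece by a vertical step followed by a horizontal segment, omitting the vertical step for the last piece. The new winding function $\tilde w$ takes the values $0,\pm1$ and has $|\tilde w|^2=\sum_{i=0}^{t-1}|r_i|=O(N)$. Each replacement changes the winding function by $O(\ell)$, within distance $O(\ell)$ of the piece. Hence $|w-\tilde w|^2$, $|n|^2$ and $|\partial w|^2$ are all bounded by $Ct$ times a power of $\ell$. The area law (\ref{area}) applies and gives
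\be
W=\exp\Big(-\frac\sigma N\sum_{i=0}^{t-1}|r_i|\Big)+o(1).
\ee
Insert this into (\ref{exact}), and let $N\to\infty$ and then $A\to\infty$. The two limit theorems give the free heat kernel from $u'$ to $u$, multiplied by the bridge average of $\exp(-\sigma\int_0^\tau|{\cal B}|)$. By the Feynman--Kac formula this is $e^{-\tau h}(u,u')$, which proves (\ref{kernel}).

Take $r=r'$, and consider the spectral measure of $N^{2/3}(H-E_0-2m)$ in the state $\Phi_r$. By (\ref{lower}) it is supported on the positive axis for large $N$. By (\ref{kernel}) its Laplace transform converges for every $\tau>0$. The continuity theorem then shows that it converges vaguely to
\be
\sum_k\psi_k(u)^2\,\delta_{\epsilon_k}.
\ee
For a given $k$, choose $u$ with $\psi_k(u)\ne0$. Every neighborhood of $\epsilon_k$ then contains a rescaled eigenvalue when $N$ is large, which completes the proof of (C). The case $k=1$, together with (\ref{lower}), proves (B).

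\section{Renormalization}

So far all masses are in lattice units, and $m\to0$ as $\beta\to\infty$. In this limit the integrals (\ref{gap}) have the known behavior \cite{RV}
\be
\beta=\frac1{4\pi}\log\frac{32}{m^2}+o(1),\qquad\sigma=6\pi m^2(1+o(1)).
\label{cont}
\ee
Let $\Lambda$ be the inverse lattice spacing, and define the renormalized coupling at the scale $\mu$ by
\be
\frac1{g_R}=\frac1g-\frac1{4\pi}\log\frac{32\Lambda^2}{\mu^2}.
\ee
At fixed $g_R$, the physical mass $\Lambda m$ tends to $\mu e^{-2\pi/g_R}$. Only the coupling has been renormalized. If $M_k$ denotes the level found in (C), we obtain the cutoff independent ratios
\be
\lim_{\beta\to\infty}\ \lim_{N\to\infty}N^{2/3}\Big(\frac{M_k}m-2\Big)=(6\pi)^{2/3}\zeta_k ,
\ee
and the gap $M$ obeys the same formula with $k=1$. These are the values predicted by the bound state equation \cite{Wit,CR}.

For the energy, write $\beta(a)$ for the first integral in (\ref{gap}). By (\ref{fN}),
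\be
-f_0=\Big[1-4\beta+\int_p\log\big(\beta(4-2\cos p_1-2\cos p_2)\big)\Big]+\int_4^a\big(\beta(a')-\beta(a)\big)\,da' .
\ee
The bracket does not involve $m$ and plays the role of the energy counter-term of \cite{OP}. By (\ref{cont}), the last term is $(m^2/4\pi)(1+o(1))$. The subtracted energy density at leading order is thus the familiar $Nm^2/4\pi$, and (A) gives the corrections to $E_0/L$ at fixed cutoff.

\section{Conclusions}

We have related the Gaussian gap equation of the $CP(N-1)$ model to the exact spectrum at finite $N$. Its solution $m$ is the mass of a confined constituent. No non-singlet state lies below $2m$ for large $N$, and the meson levels lie above this threshold by the Airy energies $\epsilon_kN^{-2/3}$. In particular, the non-singlet gap has no asymptotic expansion in integer powers of $1/N$. The estimates hold at every coupling and uniformly in the length of the system, which we have taken to be a power of two.

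Two questions remain open. In the singlet sector we have only the bound $1/\log^2N$, although the lightest singlet is also expected near $2m$. Furthermore, our errors are not uniform in $\beta$, so the cutoff is removed only after $N\to\infty$. Removing it at fixed $N$ would require a multiscale version of (\ref{torus}).

\end{document}
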